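\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Parallel Transport, the Fourier Transform\\
and the Semiclassical Measures of the Cat Map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eigenfunctions of a quantized chaotic system define, in the classical
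limit, invariant measures on phase space.
We ask which measures arise for a hyperbolic automorphism of the two-torus.
Its quantization is given by parallel transport along a geodesic in the space
of complex structures, whose ends are real polarizations related by the
Fourier transform.
We show that when the quantum period is short, this relation is the only
constraint: the semiclassical measures are exactly the limits of time averages
of $|f|^2$ and $|\hat f|^2$, $f\in L^2(\R)$, wrapped along the unstable and
stable lines.
Mixing measures are dense among them.
In particular, a semiclassical measure need not have a Lebesgue component, and
the half-entropy bound is sharp even for mixing measures.
\end{abstract}

\section{Introduction}

As Planck's constant tends to zero, the stationary states of a quantum system
give rise to invariant measures of the classical system, called semiclassical
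measures.
A basic problem of quantum chaos is to decide which invariant measures occur.
In this paper we solve this problem for the quantum cat map in the regime of
short periods, the regime in which quantum unique ergodicity is known to fail.
The answer includes mixing measures that are singular with respect to the
Lebesgue measure.

Let $A\in SL(2,\Z)$ have trace greater than $2$ and eigenvalues
$e^{\pm\lambda}$, $\lambda>0$.
It acts on the torus $\T=\R^2/\Z^2$, preserving the Lebesgue measure $\Leb$.
Its quantization is a unitary operator $M_N$ on a space of dimension $N$, where
$1/N$ is Planck's constant \cite{HB}.
Most eigenfunctions of $M_N$ equidistribute \cite{BD,Ze}, and all of them do if
$N$ avoids a set of density zero \cite{KR}.
For certain $N$, however, a power of $M_N$ with exponent about
$2\lambda^{-1}\log N$ is a scalar \cite{BoD}.
For such $N$, Faure, Nonnenmacher and De Bi\`evre \cite{FND} obtained the
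semiclassical measures $\frac12(\kappa+\Leb)$, where $\kappa$ is any invariant
probability measure.

Three restrictions are known to hold for all semiclassical measures.
The weight of the atomic part is at most that of the Lebesgue part \cite{FN}.
The entropy is at least $\lambda/2$ \cite{Br,Ri}.
The support is the whole torus \cite{Sc}, as it is for hyperbolic surfaces
\cite{DJ}.
These results leave a wide gap.
To our knowledge, all earlier examples satisfy $\mu\ge\frac12\Leb$.
It was not known whether the Lebesgue part can vanish, or whether any ergodic
measure other than $\Leb$ can occur.
For Anosov geodesic flows, Dyatlov \cite{Dy} conjectured that every
semiclassical measure dominates a positive multiple of the Liouville measure.

Our geometric picture and the Fourier form of our result draw on the work of
Kirwin and Wu \cite{KW}.
They studied the bundle of quantum Hilbert spaces over the space of linear
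complex structures, and showed that parallel transport along a geodesic is a
rescaled projection which becomes the Fourier transform when both ends go to
infinity.
The cat map is a translation along one such geodesic, whose ends are the stable
and unstable polarizations.
We observe an eigenfunction at the two ends simultaneously, half a quantum
period apart.
In the limit, the two sets of observables become functions of position and of
momentum on the real line.
We prove that every invariant state of this limiting system comes from
eigenfunctions of $M_N$.
This determines all semiclassical measures along a short-period sequence
(Theorems~\ref{thm:main} and \ref{thm:fourier}).
They form a convex set in which the mixing measures are dense.
Hence the analogue of Dyatlov's conjecture fails for the cat map, and there are
mixing semiclassical measures with entropy arbitrarily close to $\lambda/2$
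(Corollary~\ref{cor:singular}).

Here is the plan of the paper.
In Section~2, we recall the quantization of the torus, find the limiting
commutation relations at the two ends of the geodesic, and deduce a necessary
condition on semiclassical measures.
In Section~3, we prove that the condition is sufficient.
We cut an invariant state down to a finite interval of time and place copies of
it around the quantum period.
The copies do not commute, but a Gaussian factor compensates for this and gives
a positive operator.
Its classical limit is a random Riesz product.
We then express the result by means of the Fourier transform and draw the
consequences.

Several related works should be mentioned.
Singular semiclassical measures are known for the Walsh-quantized baker's map
\cite{AN} and for some quantized interval maps \cite{Gu}, where the Hilbert
space is an exact tensor product.
They also occur for modified quantizations of torus maps \cite{CKS}, and for
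automorphisms of higher-dimensional tori with invariant coisotropic subtori
\cite{Ke}.
None of these constructions applies to the usual quantization of $A$.
The comparison of a state with its evolution over a logarithmic time underlies
\cite{FND,FN,Br,Sc}, and the proofs of full support in \cite{DJ,Sc} reduce it
to an uncertainty principle for the Fourier transform.
Our theorem can be viewed as a converse to this reduction.
Noncommutative tori that are asymptotically abelian under a hyperbolic
automorphism were studied in \cite{BNS,Ne}.
Approximation of invariant states by products of blocks is standard for spin
systems \cite{Is}, and Riesz products are classical \cite{Zy}.

\section{The Cat Map and the Two Ends of Its Geodesic}

\subsection{Quantization of the torus and short periods}

Let $V=\R^2$ carry the symplectic form $\om((q,p),(q',p'))=pq'-qp'$ and the
Euclidean norm $|\cdot|$.
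Put $\Gamma=\Z^2$ and $\T=V/\Gamma$.
The characters of $\T$ are $e_n(x)=e^{2\pi i\om(n,x)}$, $n\in\Gamma$, and we
write $\hat\mu(n)=\int e_n\,d\mu$.
We fix $A\in SL(2,\Z)$ with $\tr A>2$, and write
\[ A=\eps\Pi_++\eps^{-1}\Pi_-,\qquad \eps=e^\lambda>1, \]
where $\Pi_\pm$ are the projections onto the eigenlines.
The number $\eps$ is a quadratic irrational, and the eigenlines meet $\Gamma$
only at $0$.
We have $\om(\Pi_+u,v)=\om(u,\Pi_-v)$ and $e_n\circ A^{-1}=e_{An}$.

Let $X$ be the space of functions from $\Gamma$ to the closed unit disc, with a
metric inducing pointwise convergence.
The map $\mu\mapsto\hat\mu$ identifies the set $\cM$ of $A$-invariant
probability measures, in the weak topology, with a compact convex subset
of $X$.
Its extreme points are the ergodic measures.

Let $N$ be even.
On $\cH_N=\ell^2(\Z/N\Z)$, the quantization of $e_n$, $n=(a,b)$, is
\[ (T_N(n)\psi)(j)=e^{2\pi ib(j-a/2)/N}\psi(j-a). \]
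These unitary operators act irreducibly and satisfy
\begin{equation}\label{eq:weyl}
 T_N(n)T_N(m)=e^{\pi i\om(n,m)/N}T_N(n+m),\qquad T_N(Nn)=1.
\end{equation}
Hence $T_N(n)$ depends only on $n$ modulo $2N$.
The normalized trace $\tau_N=\frac1N\tr$ vanishes on $T_N(n)$ unless
$n\in N\Gamma$.
A smooth function $g=\sum g_ne_n$ is quantized by
$\mathrm{Op}_N(g)=\sum g_nT_N(n)$.
The quantum cat map is the unitary operator $M_N$, unique up to a phase, such
that
\begin{equation}\label{eq:egorov}
 M_NT_N(n)M_N^{-1}=T_N(An).
\end{equation}
For a unit vector $\psi\in\cH_N$, define $w_\psi\in X$ by
$w_\psi(n)=\langle\psi,T_N(n)\psi\rangle$; inner products are antilinear in the
first variable.
A {\em semiclassical measure} along a sequence of integers $N\to\infty$ is a
measure $\mu$ such that $\hat\mu$ is a limit point of $w_{\psi_N}$ for some
unit eigenvectors $\psi_N$ of $M_N$.

A {\em short-period sequence} with constant $c>0$ is a sequence of pairs of
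positive integers $(N,k)$, with $N$ even and $N\to\infty$, such that
\begin{equation}\label{eq:short}
 A^{2k}\equiv I\pmod{2N},\qquad \eps^k-\eps^{-k}=cN.
\end{equation}
The second condition is only a normalization.
Indeed, if the first holds and $2k\le2\lambda^{-1}\log N+O(1)$, then the
integer matrices $(A^k-A^{-k})/N$ are bounded, so $(\eps^k-\eps^{-k})/N$ takes
finitely many values.

\begin{lemma}\label{lem:short}
1. For every $A$, there is a short-period sequence with
$c=2(\eps-\eps^{-1})$.\\
2. Along any short-period sequence, $M_N^{2k}$ is a scalar.
The constant $c$ is a quadratic irrational, the matrix $K=c(\Pi_+-\Pi_-)$ has
even integer entries, and
\begin{equation}\label{eq:half}
 N^{-1}A^k=c\,\Pi_++N^{-1}\eps^{-k}I.
\end{equation}
\end{lemma}

\begin{proof}
1. The numbers $u_k=(\eps^k-\eps^{-k})/(\eps-\eps^{-1})$ satisfy $u_0=0$,
$u_1=1$ and $u_{k+1}=(\tr A)u_k-u_{k-1}$.
They are integers, and they are periodic modulo $4$ because the recursion is
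reversible.
So $4\mid u_k$ for infinitely many $k$.
For these $k$, take $N=u_k/2$ and use $A^k-A^{-k}=u_k(A-A^{-1})$.

2. By \eqref{eq:egorov} and \eqref{eq:short}, $M_N^{2k}$ commutes with every
$T_N(n)$, so it is a scalar.
We have $c=(u_k/N)(\eps-\eps^{-1})$, where
$\eps-\eps^{-1}=2\eps-\tr A$ is a quadratic irrational.
Also $K=(A^k-A^{-k})/N$, which is even by \eqref{eq:short}.
Finally, \eqref{eq:half} follows from $\eps^k=cN+\eps^{-k}$.
\end{proof}

For Arnold's matrix $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$,
this gives $N=4,72,1292,\dots$ and $c=2\sqrt5$.
From now on we fix a short-period sequence, and all limits in $N$ or $k$ are
taken along it.
The letter $C$ denotes positive constants that depend only on $A$ and $c$.

\subsection{The limit at the two ends}

We first give a geometric interpretation of the definitions that follow.
Each compatible complex structure $J$ on $V$ gives an $N$-dimensional space of
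theta functions.
These spaces form a bundle over the upper half-plane, whose projectively flat
connection \cite{ADPW} identifies each of them with $\cH_N$.
The operator $M_N$ is the action of $A$ followed by parallel transport back to
the original fiber; compare \cite{Ze}.
The geodesic preserved by $A$ ends at the two eigenlines, and $A^k$ moves a
point along it by about $k$ times a fixed length.

The observables at the two ends of such a segment are $T_N(n)$ and
$T_N(A^kn')$.
To see them from the midpoint, apply $A^{-k/2}$ and measure lengths in units of
$N^{-1/2}$.
For $d=(n,n')\in\Gamma^2$, we get
\begin{equation}\label{eq:iota}
 N^{-1/2}A^{-k/2}(n+A^kn')\longrightarrow
 \iota(d)=\sqrt c\,(\Pi_-n+\Pi_+n').
\end{equation}
So in the limit the two families are translations along the two eigenlines.
Each family acts by multiplication in one of the two real polarizations, and
parallel transport between these polarizations is the Fourier transform
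\cite{KW}.

The proofs will use the form $\Theta=\iota^*\om$ on
$\Gamma^2$.
For $d=(n,n')$ and $d'=(m,m')$,
\begin{equation}\label{eq:Theta}
 \Theta(d,d')=c\,\om(n,\Pi_+m')-c\,\om(m,\Pi_+n').
\end{equation}
Let $A$ act diagonally on $\Gamma^2$, and let $\sigma(n,n')=(n',n)$.

\begin{lemma}\label{lem:Theta}
1. $N^{-1}\om(n+A^kn',m+A^km')\to\Theta(d,d')$.\\
2. $\Theta(Ad,Ad')=\Theta(d,d')$ and
$\Theta(\sigma d,\sigma d')\equiv\Theta(d,d')\pmod 2$.
\end{lemma}

\begin{proof}
Part 1 follows from \eqref{eq:iota}, since $A^{-k/2}$ preserves $\om$.
The invariance under $A$ holds because $A$ commutes with $\Pi_+$.
For $\sigma$, use \eqref{eq:Theta} and
$c\,\om(n,\Pi_+m)+c\,\om(m,\Pi_+n)=\om(n,Km)\in2\Z$.
\end{proof}

The limiting commutation relations have a concrete model.
Choose eigenvectors $v_\pm$ with $Av_\pm=\eps^{\pm1}v_\pm$ and
$\om(v_-,v_+)=c$.
On $L^2(\R)$, let $Q$ be multiplication by the variable $s$, let
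$P=\frac1{2\pi i}\frac d{ds}$, and put
\begin{equation}\label{eq:W}
 W(n,n')=\exp2\pi i\big(\om(n,v_+)Q+\om(n',v_-)P\big).
\end{equation}
Since $[Q,P]=i/2\pi$ and $c\,\Pi_+m=-\om(m,v_-)v_+$, we have
\begin{equation}\label{eq:Wrel}
 W(d)W(d')=e^{\pi i\Theta(d,d')}W(d+d').
\end{equation}
Note that $W(n,0)=e_n(Qv_+)$ and $W(0,n)=e_n(Pv_-)$.

\subsection{Positivity and admissible states}

Let $\beta$ be a real alternating form on $G=\Z^j$.
A function $\varphi\colon G\to\C$ is {\em $\beta$-positive} if $\varphi(0)=1$
and the kernel
\[ (a,b)\longmapsto e^{-\pi i\beta(a,b)}\varphi(b-a) \]
is positive semidefinite.
Then $|\varphi|\le1$ and $\varphi(-a)=\overline{\varphi(a)}$.
The notion depends only on $\beta$ modulo $2$.
It is preserved by convex combinations, by pointwise limits of
$(\beta,\varphi)$, and by pulling back $(\beta,\varphi)$ under homomorphisms.
For $\beta=0$ it is ordinary positive definiteness.

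A {\em $\beta$-representation} is a family of unitary operators $U(a)$ with
$U(a)U(b)=e^{\pi i\beta(a,b)}U(a+b)$.
For a unit vector $f$, the function $\langle f,U(a)f\rangle$ is
$\beta$-positive, because its kernel is $\langle U(a)f,U(b)f\rangle$.
We need the following standard facts.

\begin{lemma}\label{lem:pos}
1. The product of a $\beta$-positive and a $\beta'$-positive function is
$(\beta+\beta')$-positive.\\
2. The Gaussian $e^{-\eta|a|^2}$ is $\beta$-positive if
$2\eta\ge\pi\|\beta\|$, where $\|\beta\|$ is the Euclidean operator norm.\\
3. If $\varphi$ is $\beta$-positive with finite support, then
$\sum_a\overline{\varphi(a)}\,U(a)\ge0$ in every $\beta$-representation.
\end{lemma}

\begin{proof}
1. This is the Schur product theorem.

2. The kernel is
$e^{-\eta|a|^2}e^{-\eta|b|^2}\exp\big(2\eta\,a\cdot b-\pi i\beta(a,b)\big)$.
The last exponent is a positive semidefinite kernel, and so is its exponential.

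3. Let $f$ be a unit vector.
Since $\bar\varphi$ is $(-\beta)$-positive, the function
$\overline{\varphi(a)}\langle f,U(a)f\rangle$ is positive definite by part 1.
It has finite support, so its Fourier transform is nonnegative everywhere.
The value at the trivial character is its sum.
\end{proof}

For $R>0$, we will use the Fej\'er cutoff
\[ F_R(a,b)=(1-2|a|/R)_+\,(1-2|b|/R)_+,\qquad(a,b)\in\Gamma. \]
It is positive definite, it vanishes for $|n|>R$, and $F_R(n)\ge1-4|n|/R$.

An {\em admissible state} is a $\Theta$-positive function $\varphi$ on
$\Gamma^2$ that is invariant under $A$ and $\sigma$.
Since $\Theta$ vanishes on $\Gamma\times\{0\}$, Bochner's theorem gives
$\mu\in\cM$ with $\hat\mu(n)=\varphi(n,0)$.
We call $\mu$ the {\em marginal} of $\varphi$.
Let $\cS_c\subset\cM$ be the set of marginals of admissible states.
It is compact and convex.

\begin{prop}\label{prop:nec}
If $\psi_N$ are unit eigenvectors of $M_N$, then every limit point of
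$w_{\psi_N}$ in $X$ belongs to $\cS_c$.
\end{prop}

\begin{proof}
Put $\varphi_N(n,n')=w_{\psi_N}(n+A^kn')$.
By \eqref{eq:weyl}, $\varphi_N$ is positive for the form in
Lemma~\ref{lem:Theta}.1.
By \eqref{eq:egorov}, $w_{\psi_N}$ is $A$-invariant, and hence so is
$\varphi_N$.
It is also $\sigma$-invariant, because
$A^k(n+A^kn')\equiv n'+A^kn\pmod{2N}$.
Any subsequence has a further subsequence along which $\varphi_N$ converges
pointwise, and the limit is an admissible state.
\end{proof}

\section{Determination of the Semiclassical Measures}

\subsection{Random Riesz products}

Fix an admissible state $\varphi$ with marginal $\mu$.
Let $L$ be an integer, sufficiently large in terms of $A$ and $c$.
It will be the spacing in time between copies of $\varphi$.
Put
\begin{equation}\label{eq:param}
 R=\eps^{L/2}/L,\qquad\eta=L\eps^{-L},\qquad
 \chi_L(n)=F_R(n)\,e^{-\eta|n|^2},
\end{equation}
and
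\[ \varphi_L(n,n')=\varphi(n,n')\,\chi_L(n)\,\chi_L(n'). \]
This function is $\sigma$-invariant and vanishes unless $|n|,|n'|\le R$.

Let $k\ge L$, and write $|t|_k$ for the distance from $t\in\Z$ to $2k\Z$.
If $[t]\in[-k,k]$ is congruent to $t$ modulo $2k$, then $|[t]|=k-|t-k|_k$.
Therefore
\begin{equation}\label{eq:decay}
 A^t\equiv A^{[t]}\pmod{2N},\qquad
 N^{-1}\|A^{[t]}\|\le C\eps^{-|t-k|_k}.
\end{equation}
A set $I\subset\Z$ is {\em separated} if $|t-t'|_k\ge L$ for distinct
$t,t'\in I$.
In that case, for $t_0\in I$,
\begin{equation}\label{eq:geom}
 \sum_{t\in I\setminus\{t_0\}}\eps^{-|t-t_0|_k}
 \le2\sum_{j\ge1}\eps^{-jL}\le C\eps^{-L}.
\end{equation}

\begin{lemma}\label{lem:sep}
Let $I$ be separated, and let $a_t\in\Gamma$, $|a_t|\le2R$, for $t\in I$.
Suppose that $m_1,m_2\in\Gamma$, $s_1,s_2\in\Z$ and
\begin{equation}\label{eq:rel}
 \sum_{t\in I}A^ta_t-A^{s_1}m_1-A^{s_2}m_2\in N\Gamma.
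\end{equation}
1. If $m_1=m_2=0$, then all $a_t$ vanish.\\
2. There is an integer $D$, depending only on $A,L,m_1,m_2$, such that $a_t=0$
whenever $|t-s_1|_k>D$ and $|t-s_2|_k>D$.\\
3. Both statements hold with the ordinary distance on $\Z$, if $I$ is a finite
set with gaps at least $L$ and the vector in \eqref{eq:rel} is zero.
\end{lemma}

\begin{proof}
Choose $D\ge0$ with $\eps^{-D}|m_j|\le R\eps^{-L}$ for $j=1,2$.
Let $t_0\in I$.
In part 2, assume that $|t_0-s_j|_k>D$ for $j=1,2$.
Multiply \eqref{eq:rel} by $N^{-1}A^{k-t_0}$ and work modulo $\Gamma$.
By \eqref{eq:half}, the term $t=t_0$ is $c\,\Pi_+a_{t_0}$ up to an error of size
$CR\eps^{-2k}$.
By \eqref{eq:decay} and \eqref{eq:geom}, all the other terms together are
congruent to a vector of size at most $CR\eps^{-L}$.
Since $c\,\Pi_+=\frac12K+\frac c2I$ and $\frac12K$ is an integer matrix,
\[ \dist\big(\tfrac c2a_{t_0},\Gamma\big)\le CR\eps^{-L}. \]
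Suppose $a_{t_0}\ne0$.
Liouville's inequality for the quadratic irrational $c/2$, applied to a nonzero
coordinate of $a_{t_0}$, shows that the left side is at least $1/(CR)$.
This is impossible for large $L$, because $R^2\eps^{-L}=L^{-2}$.
Parts 1 and 2 follow.
For part 3, apply them with $k$ so large that the two distances agree on
$I\cup\{s_1,s_2\}$.
\end{proof}

Let $\bt\subset\Z$ be a set with gaps at least $L$.
An {\em expansion} of $n\in\Gamma$ along $\bt$ is a finite sum
\[ n=\sum_{t\in\bt}A^ta_t,\qquad a_t\in\Gamma,\quad|a_t|\le R. \]
By Lemma~\ref{lem:sep}, $n$ has at most one expansion.
Moreover, an expansion of $A^sn$ involves only times with $|t-s|\le D$, where
$D$ is independent of $s$ and $\bt$.

The trigonometric polynomial $p=\sum_n\overline{\varphi_L(n,0)}\,e_n$ is
nonnegative, by Lemma~\ref{lem:pos} with $\beta=0$.
Consider the measures
\[ \prod_{t\in\bt,\ |t|\le j}p(A^{-t}x)\,dx. \]
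They have mass one, since $0$ has only the trivial expansion.
Each of their Fourier coefficients is constant for large $j$.
So they converge to a probability measure $\nu_\bt$, a Riesz product, with
\begin{equation}\label{eq:riesz}
 \hat\nu_\bt(n)=\begin{cases}
 \prod_t\varphi_L(a_t,0)&\text{if $n=\sum_tA^ta_t$ is an expansion along $\bt$,}\\
 0&\text{if $n$ has no expansion.}\end{cases}
\end{equation}
The number $\hat\nu_\bt(n)$ depends only on $\bt\cap[-D,D]$, and
\begin{equation}\label{eq:cov}
 \hat\nu_{\bt+s}(A^sn)=\hat\nu_\bt(n).
\end{equation}

Now let $\bt$ be the stationary renewal process on $\Z$ whose gaps are $L$ or
$L+1$, each with probability $\frac12$.
The waiting time until the next point is an irreducible aperiodic finite Markov
chain, so this process is mixing.
Each integer belongs to $\bt$ with probability $1/(L+\frac12)$.
We define
\[ \mu_L=\E\,\nu_\bt. \]

\begin{prop}\label{prop:riesz}
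1. The measure $\mu_L$ is $A$-invariant and mixing.\\
2. $\mu_L\to\mu$ as $L\to\infty$.
\end{prop}

\begin{proof}
1. Invariance follows from \eqref{eq:cov} and stationarity.
Fix $n,m\in\Gamma$, and suppose that $n+A^sm$ has an expansion $(a_t)$.
By Lemma~\ref{lem:sep}, it involves only times within a distance $D$ of $0$ or
$s$.
For $s>2D$, we therefore have
\[ \Big(n-\sum_{|t|\le D}A^ta_t\Big)
   +A^s\Big(m-\sum_{|t-s|\le D}A^{t-s}a_t\Big)=0. \]
Both brackets lie in a finite subset of $\Gamma$ that is independent of $s$ and
$\bt$.
Since $|A^sm'|\to\infty$ for each nonzero $m'\in\Gamma$, both vanish when $s$
is large.
So $n$ and $A^sm$ have expansions, which involve disjoint sets of times.
Conversely, for large $s$, expansions of $n$ and $A^sm$ add up to an expansion
of their sum.
Thus, for all large $s$ and all $\bt$,
\[ \hat\nu_\bt(n+A^sm)=\hat\nu_\bt(n)\,\hat\nu_{\bt-s}(m). \]
Take expectations.
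Since the renewal process is mixing,
$\hat\mu_L(n+A^sm)\to\hat\mu_L(n)\hat\mu_L(m)$ as $s\to\infty$.
The characters span a dense subspace of $L^2(\mu_L)$, so $\mu_L$ is mixing.

2. Fix $n$, and let $h=\frac L2-3\lambda^{-1}\log L$.
The interval $[-h,h]$ contains at most one point of $\bt$.
It contains one with probability at least $(2h-1)/(L+\frac12)$, which tends
to $1$.
If $t$ is such a point, then
\[ |A^{-t}n|\le C\eps^h|n|=C|n|R/L^2. \]
So for large $L$, $n=A^t(A^{-t}n)$ is an expansion.
By the invariance of $\varphi$,
\[ \hat\nu_\bt(n)=\hat\mu(n)\,\chi_L(A^{-t}n). \]
The last factor tends to $1$ uniformly in $t$, since $\eta R^2=1/L$.
Hence $\hat\mu_L(n)\to\hat\mu(n)$.
\end{proof}

\subsection{Construction of the eigenfunctions}

We now quantize the Riesz product.
One copy of $\varphi_L$ is placed at each pair of times $(t,t+k)$, so that it
accounts for the large commutator between them.
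The remaining commutators are small, and the Gaussian in \eqref{eq:param}
compensates for them.

\begin{prop}\label{prop:rho}
Fix a sufficiently large $L$.
For $k\ge L$, there are operators $\rho_N\ge0$ on $\cH_N$, commuting with
$M_N$, such that $\tau_N(\rho_N)=1$ and
\[ \lim_{N\to\infty}\tau_N\big(\rho_NT_N(n)\big)=\hat\mu_L(n)
   \qquad\text{for every }n\in\Gamma. \]
\end{prop}

\begin{proof}
Fix $\bt$ for the moment.
Put $I_0=\bt\cap[0,k-L]$ and $I=I_0\cup(I_0+k)$.
The set $I$ is separated, and it is invariant under $t\mapsto t+k$ modulo $2k$.
For $a=(a_t)\in\Gamma^I$, let
\[ S(a)=\sum_{t\in I}A^ta_t,\qquad
   \Phi(a)=\prod_{t\in I_0}\varphi_L(a_t,a_{t+k}). \]
The function $\Phi$ has finite support.
Define
\begin{equation}\label{eq:rho}
 \rho_{N,\bt}=\sum_{a\in\Gamma^I}\overline{\Phi(a)}\,T_N(S(a)).
\end{equation}

We first show that $\rho_{N,\bt}\ge0$.
For $|t|<2k$, choose $[t]=t$ if $|t|\le k$, and $[t]=t\mp2k$ if $\pm t>k$.
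Then $[-t]=-[t]$, so
\[ \beta(a,b)=N^{-1}\sum_{s,t\in I}\om\big(a_s,A^{[t-s]}b_t\big) \]
is an alternating form.
By \eqref{eq:decay}, it is congruent to $N^{-1}\om(S(a),S(b))$ modulo $2$.
Hence $a\mapsto T_N(S(a))$ is a $\beta$-representation.
Write
\begin{equation}\label{eq:split}
 \beta(a,b)=\sum_{t\in I_0}\Theta\big((a_t,a_{t+k}),(b_t,b_{t+k})\big)
 +\beta'(a,b).
\end{equation}
By \eqref{eq:half} and \eqref{eq:Theta}, the $2\times2$ blocks of $\beta'$ with
$t-s=\pm k$ have norm at most $C\eps^{-2k}$.
By \eqref{eq:decay}, every other block has norm at most
$C\eps^{-|t-s-k|_k}$.
As $s+k$ is congruent to a point of $I$, \eqref{eq:geom} bounds the sum of
these norms in each row and each column by $C\eps^{-L}$.
Schur's test gives $\|\beta'\|\le C\eps^{-L}$.
So $\pi\|\beta'\|\le2\eta$ for large $L$, uniformly in $k$ and $\bt$.
Now
\[ \Phi(a)=\prod_{t\in I_0}\varphi(a_t,a_{t+k})\cdot
   \prod_{t\in I}F_R(a_t)\cdot e^{-\eta|a|^2}. \]
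By Lemma~\ref{lem:pos}, the first factor is positive for the sum in
\eqref{eq:split}, the second is positive definite, and the third is
$\beta'$-positive.
Thus $\Phi$ is $\beta$-positive, and $\rho_{N,\bt}\ge0$ by
Lemma~\ref{lem:pos}.3.
By Lemma~\ref{lem:sep}.1, only $a=0$ contributes to the trace of
\eqref{eq:rho}, so $\tau_N(\rho_{N,\bt})=1$.

Next we compute expectation values.
Fix $n\in\Gamma$, and take $D$ from Lemma~\ref{lem:sep} with $m_1=n$, $m_2=0$.
Replacing $a$ by $-a$ in \eqref{eq:rho}, we get
\[ \tau_N\big(\rho_{N,\bt}T_N(A^sn)\big)
   =\sum_a\Phi(a)\,\tau_N\big(T_N(-S(a))T_N(A^sn)\big). \]
A nonzero term requires $|a_t|\le R$ for all $t$ and $S(a)-A^sn\in N\Gamma$.
Suppose that $D\le s\le k-L-D$.
By Lemma~\ref{lem:sep}.2, such an $a$ is supported in
\[ I\cap[s-D,s+D]=\bt\cap[s-D,s+D]. \]
Then $A^{-s}S(a)-n$ is an element of $N\Gamma$ whose length is bounded
independently of $N$, $s$ and $\bt$.
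It is zero for large $N$, so $a$ is an expansion of $A^sn$ along $\bt$.
Conversely, any expansion of $A^sn$ is supported in the same interval and
occurs in the sum.
By \eqref{eq:riesz}, for large $N$,
\begin{equation}\label{eq:expect}
 \tau_N\big(\rho_{N,\bt}T_N(A^sn)\big)=\hat\nu_\bt(A^sn),
 \qquad D\le s\le k-L-D.
\end{equation}
The same argument applies at time $s+k$, with $a$ supported in $I_0+k$.
Since $\varphi_L(0,m)=\varphi_L(m,0)$, it shows that \eqref{eq:expect} remains
true when $A^s$ is replaced by $A^{s+k}$ on the left.

Finally, put
\[ \rho_N=\frac1{2k}\sum_{s=0}^{2k-1}M_N^{-s}\,(\E\rho_{N,\bt})\,M_N^s. \]
This operator is positive and $\tau_N(\rho_N)=1$.
It commutes with $M_N$ because $M_N^{2k}$ is a scalar.
By \eqref{eq:egorov},
\[ \tau_N\big(\rho_NT_N(n)\big)
   =\frac1{2k}\sum_{s=0}^{2k-1}\E\,\tau_N\big(\rho_{N,\bt}T_N(A^sn)\big). \]
All terms have modulus at most $1$.
By \eqref{eq:expect} and the invariance of $\mu_L$, all but at most $2L+4D$ of
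them equal $\hat\mu_L(n)$.
\end{proof}

The operator $\rho_N$ is a mixture of eigenvectors.
Ergodicity allows us to select a single one.

\begin{thm}\label{thm:main}
Consider a short-period sequence with constant $c$.\\
1. The set of semiclassical measures along it is $\cS_c$.
For every $\mu\in\cS_c$, there are unit eigenvectors $\psi_N$ of $M_N$ such
that $w_{\psi_N}\to\hat\mu$ along the whole sequence.\\
2. This set is compact and convex, and the mixing measures are dense in it.
\end{thm}

\begin{proof}
1. One inclusion is Proposition~\ref{prop:nec}.
Let $X_N\subset X$ be the compact set of all $w_\psi$, where $\psi$ is a unit
eigenvector of $M_N$.
We must show that $\dist(\hat\mu,X_N)\to0$ for each $\mu\in\cS_c$.

Construct $\mu_L$ and $\rho_N$ from an admissible state with marginal $\mu$.
Choose an orthonormal basis $(\psi_j)$ of common eigenvectors of $M_N$ and
$\rho_N$, and let $Np_j$ be the corresponding eigenvalues of $\rho_N$.
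Then $\sum_jp_j\delta_{w_{\psi_j}}$ is a probability measure on $X_N$.
By Proposition~\ref{prop:nec}, any weak limit point of these measures is
supported in $\cM$.
By Proposition~\ref{prop:rho}, its barycenter is $\hat\mu_L$.
Since $\mu_L$ is mixing, it is an extreme point of $\cM$, and so the limit point
is the point mass at $\hat\mu_L$.
It follows that $\dist(\hat\mu_L,X_N)\to0$.
Consequently
\[ \limsup_{N\to\infty}\,\dist(\hat\mu,X_N)\le\dist(\hat\mu,\hat\mu_L), \]
and the right side tends to $0$ as $L\to\infty$ by
Proposition~\ref{prop:riesz}.2.

2. We have just seen that each $\mu_L$ is a semiclassical measure, so it lies
in $\cS_c$.
These measures are mixing and converge to $\mu$.
Compactness and convexity are clear from the definition of $\cS_c$.
\end{proof}

\subsection{Semiclassical measures from the Fourier transform}

The set $\cS_c$ can be described directly by wave functions on the line.
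Let $f\in L^2(\R)$ be a unit vector and
$\hat f(\xi)=\int f(s)e^{-2\pi is\xi}\,ds$.
Let $\mu_f^+$ be the image of $|f(s)|^2ds$ under $s\mapsto sv_+\in\T$, and let
$\mu_f^-$ be the image of $|\hat f(\xi)|^2d\xi$ under $\xi\mapsto\xi v_-\in\T$.
For an integer $T\ge1$, put
\[ \mu_{f,T}=\frac1{2T}\sum_{t=0}^{T-1}A^t_*\big(\mu_f^++\mu_f^-\big). \]

\begin{thm}\label{thm:fourier}
A measure $\mu$ is a semiclassical measure along a short-period sequence with
constant $c$ if and only if $\mu=\lim_j\mu_{f_j,T_j}$ for some unit vectors
$f_j\in L^2(\R)$ and integers $T_j\to\infty$.
Moreover, for each fixed $T$, every such $\mu$ lies in the closure of the set
of all $\mu_{f,T}$.
\end{thm}

\begin{proof}
The function $\varphi_f(d)=\langle f,W(d)f\rangle$ is $\Theta$-positive by
\eqref{eq:Wrel}.
We have $\varphi_f(n,0)=\hat\mu_f^+(n)$ and $\varphi_f(0,n)=\hat\mu_f^-(n)$.
Put
\[ \varphi_{f,T}(d)=\frac1{2T}\sum_{t=0}^{T-1}
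   \big(\varphi_f(A^{-t}d)+\varphi_f(\sigma A^{-t}d)\big). \]
This function is $\Theta$-positive by Lemma~\ref{lem:Theta}.2.
It is $\sigma$-invariant, it changes by at most $2/T$ under $A$, and
$\varphi_{f,T}(n,0)=\hat\mu_{f,T}(n)$.
So its limit points as $T\to\infty$ are admissible states, and the limit points
of $\mu_{f,T}$ lie in $\cS_c$.

Conversely, let $\varphi$ be an admissible state with marginal $\mu$.
We claim that $\varphi$ is a pointwise limit of functions $\varphi_f$.
To see this, we send the vacuum to infinity along another geodesic.
The Gaussians
\[ g_r(s)=(2/r^2)^{1/4}\exp\big(\pi i\alpha s^2-\pi s^2/r^2\big),
   \qquad r>0,\ \alpha\in\R, \]
satisfy
\begin{equation}\label{eq:gauss}
 \big\langle g_r,e^{2\pi i(aQ+bP)}g_r\big\rangle
 =\exp\Big(-\frac\pi2\big(r^2(a+\alpha b)^2+r^{-2}b^2\big)\Big).
\end{equation}
The pairs $(a,b)=(\om(n,v_+),\om(n',v_-))$ with $(n,n')\ne0$ are nonzero and
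countable in number.
Choose $\alpha$ so that $a+\alpha b\ne0$ for all of them.
Then $\langle g_r,W(d)g_r\rangle\to0$ as $r\to\infty$ for each $d\ne0$.
Hence the vector states of $g_r$ converge, on the $C^*$-algebra generated by
the $W(d)$, to a state $\tau$ with $\tau(W(d))=0$ for $d\ne0$.
By \eqref{eq:Wrel}, $\tau$ is a trace.

For any $R>0$, put $\varphi^R(n,n')=\varphi(n,n')F_R(n)F_R(n')$ and
$\rho=\sum_d\overline{\varphi^R(d)}\,W(d)$.
By Lemma~\ref{lem:pos}, $\rho\ge0$, and $\tau(\rho)=1$.
For $f=\rho^{1/2}g_r/\|\rho^{1/2}g_r\|$ and $r\to\infty$,
\[ \varphi_f(d)\longrightarrow\tau\big(\rho^{1/2}W(d)\rho^{1/2}\big)
   =\tau\big(\rho W(d)\big)=\varphi^R(d). \]
Letting $R\to\infty$ proves the claim.
Since $\varphi$ is invariant under $A$ and $\sigma$, the convergence
$\varphi_f\to\varphi$ implies $\mu_{f,T}\to\mu$ for each fixed $T$.
A diagonal argument and Theorem~\ref{thm:main} complete the proof.
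\end{proof}

A compact convex set of measures is determined by the maxima of integrals over
it.
Here these maxima are given by a spectral problem on the line.

\begin{cor}
Let $g$ be a smooth real function on $\T$, and let
\[ H_T=\frac1{2T}\sum_{t=0}^{T-1}
   \big(g(\eps^tQv_+)+g(\eps^{-t}Pv_-)\big). \]
Then, with $\psi$ ranging over the unit eigenvectors of $M_N$,
\[ \lim_{N\to\infty}\max_\psi\,\langle\psi,\mathrm{Op}_N(g)\psi\rangle
   =\max_{\mu\in\cS_c}\int g\,d\mu
   =\lim_{T\to\infty}\max\operatorname{spec}H_T. \]
\end{cor}

\begin{proof}
The first equality follows from Theorem~\ref{thm:main}.1.
The second follows from Theorem~\ref{thm:fourier}, since
$\int g\,d\mu_{f,T}=\langle f,H_Tf\rangle$.
\end{proof}

We come to the question of the Lebesgue component.
Write $h(\mu)$ for the Kolmogorov--Sinai entropy of $A$ with respect to $\mu$.
It is an affine function on $\cM$ with $h(\Leb)=\lambda$, and it is upper
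semicontinuous because $A$ is expansive \cite{Wa}.
By Young's formula \cite{Yo}, if $\mu$ is ergodic, then the infimum of the
Hausdorff dimensions of sets of full measure is $2h(\mu)/\lambda$.

\begin{cor}\label{cor:singular}
Let $A\in SL(2,\Z)$ with $\tr A>2$, and consider any short-period sequence.\\
1. For every $\delta>0$, there is a mixing semiclassical measure $\mu$ that is
singular with respect to $\Leb$ and has $h(\mu)<\frac\lambda2(1+\delta)$.
It is carried by a set of Hausdorff dimension less than $1+\delta$.\\
2. The ergodic measures that are singular with respect to $\Leb$ form a dense
$G_\delta$ subset of the set of semiclassical measures.
\end{cor}

\begin{proof}
1. We may assume $\delta<1$.
Take $f=g_r$ with $\alpha=0$, and let $r\to0$.
By \eqref{eq:gauss}, $\mu_f^+\to\delta_0$ and $\mu_f^-\to\Leb$.
So Theorem~\ref{thm:fourier} shows that $\cS_c$ contains the measure
$\frac12(\delta_0+\Leb)$ of \cite{FND}, whose entropy is $\lambda/2$.
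By Theorem~\ref{thm:main}.2 and upper semicontinuity, $\cS_c$ contains a mixing
measure $\mu$ with $h(\mu)<\frac\lambda2(1+\delta)$.
Then $\mu\ne\Leb$, and distinct ergodic measures are mutually singular.
The bound on the dimension follows from Young's formula.

2. The ergodic measures are the extreme points of the metrizable compact convex
set $\cM$, so they form a $G_\delta$ set.
By Theorem~\ref{thm:main}.2, their intersection with $\cS_c$ is dense in
$\cS_c$.
By part 1, the convex set $\cS_c$ has more than one point, and hence no
isolated point.
So removing $\Leb$ leaves a dense $G_\delta$ subset.
\end{proof}

Every semiclassical measure has entropy at least $\lambda/2$ \cite{Br}, so the
constants in part 1 cannot be lowered.
We do not know whether an ergodic semiclassical measure can have entropy
exactly $\lambda/2$.
The short period is essential to our construction, which says nothing about
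other sequences of $N$ or about Dyatlov's conjecture for geodesic flows.
It does show that the Lebesgue component cannot be obtained from properties
that those flows share with the quantum cat map.

\end{document}
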